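\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Bt}{\widetilde{B}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\ddb}{\partial\bar\partial}

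\title{The Hitchin Symbol and a Non-Abelian Theorem of the Fixed Part}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a theorem of the fixed part for the monodromy action on moduli of unitary local systems, for smooth projective families of any relative dimension. On a dense open set, every invariant semi-algebraic submanifold splits into a fixed part, where the monodromy is isometric, and a variable part, along which all invariant measurable functions are constant. For complex submanifolds this splitting is a local K\"ahler product. We deduce that almost every orbit is dense in a real-analytic submanifold, and that the monodromy of any non-isotrivial family of \'etale double covers is weakly mixing on the higher-rank Prym varieties.
\end{abstract}

\maketitle

\section{Introduction}

The theorem of the fixed part of Griffiths, Deligne and Schmid \cite{deligne,schmid} is one of the basic facts about families of projective varieties. For a family of abelian varieties it can be read as a statement in dynamics. The monodromy acts on a real torus. The tangent bundle of this torus is the sum of a part where the Hodge structure does not move and a complement, and a character of the torus has finite orbit exactly when it is constant along the complement.

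The non-abelian counterparts of these tori are the moduli spaces of unitary local systems. Again a fixed symplectic manifold carries a varying complex structure. For curves, Hitchin \cite{hitchin} found that the variation is given by a holomorphic symmetric tensor, and used it as the symbol of a heat operator for non-abelian theta functions. Baier, Bolognesi, Martens and Pauly \cite{BBMP} extended this to the higher-rank Prym varieties of Zelaci, in order to study the monodromy of the resulting connections \cite{BBMP25}. That monodromy quantises a non-linear action of the fundamental group of the base on the moduli space itself.

Our purpose here is to prove a theorem of the fixed part for this non-linear action (Theorem \ref{main}). It applies to any smooth projective family over a quasi-projective base, with fibres of any dimension, and to any connected invariant semi-algebraic submanifold $Z$ of the moduli space. For instance, $Z$ can be a component of the smooth locus of the moduli space, or of the real Zariski closure of an orbit. We show that on a dense open set $Z$ carries two orthogonal foliations, which do not depend on the point of the base. Along the first the metric is constant and the monodromy is isometric. The leaves of the second are complex for every complex structure in the family, and every measurable function whose translates span a finite-dimensional subspace of $L^2(Z)$ is constant on them. If $Z$ is complex, the foliations extend to all of $Z$ and make it locally a K\"ahler product.

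It follows that the ergodic decomposition is cut out by real-analytic functions, and that almost every orbit in $Z$ is dense in a real-analytic submanifold (Theorem \ref{closures}). If there is no fixed part, the action is weakly mixing and all orbits are dense outside a set of Hausdorff codimension at least two (Theorem \ref{dense}). This is always the case for higher-rank Prym varieties, unless the family is isotrivial (Theorem \ref{prym}).

Non-abelian forms of the theorem of the fixed part were known for a single local system with finite orbit, see Katzarkov--Pantev \cite{KP} and Esnault--Kerz \cite{EK}. The action on the whole moduli space has been studied mostly for curves. Ergodicity of the mapping class group is due to Goldman \cite{goldman97} and Pickrell--Xia \cite{PX}. Katzarkov, Pantev and Simpson \cite{KPS} found Zariski dense orbits for Lefschetz pencils of high degree, and Banerjee \cite{banerjee} recently proved ergodicity for such pencils. Cantat, Dupont and Martin-Baillon \cite{CDM} classified stationary measures on Markov surfaces. All of these results use explicit knowledge of the group that acts. We use only that it comes from an algebraic family. Some such hypothesis is needed, since even a pseudo-Anosov mapping class can have invariant KAM circles \cite{FGLM}.

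The proofs construct plurisubharmonic functions on the base, and then use that these have to be constant. For Hodge norms of invariant tensors this is the argument of Griffiths and Schmid. Its use in dynamics goes back to Kontsevich and Forni \cite{forni}, and Lemma \ref{invtensor} is modelled on Filip's theorem of the fixed part for the Kontsevich--Zorich cocycle \cite{filip}. We add two ingredients. Holomorphicity of Hitchin's symbol forces the variable part to be integrable. Moreover, the resolvent of the Laplacian \emph{of the moduli space} is a plurisuperharmonic function on the base, by the identity (\ref{key}).

We should say what is not proved. On each $Z$ our results describe almost every orbit. They do not classify all orbit closures, nor the singular invariant measures, and we only treat local systems with central stabiliser. We also do not determine the monodromy of the Prym--Hitchin connection at any given level.

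The paper is laid out as follows. Section \ref{setup} contains the linear algebra, and explains how moduli of local systems fit into a common framework. In Section \ref{geometry} we construct the two foliations and prove the splitting theorem. In Section \ref{ergodic} we study the resolvent and obtain the ergodic decomposition. Section \ref{projective} gives the result for smooth projective families, and Section \ref{pryms} treats higher-rank Prym varieties.

\section{Families of Hitchin type}\label{setup}

Throughout, $B$ is a smooth connected quasi-projective complex variety, $\Bt$ is its universal cover, and $\Gamma=\pi_1(B)$. A \emph{disc} is a holomorphic map $t\mapsto b(t)$ from the unit disc to $\Bt$, and along a disc we write $\partial=\partial/\partial t$. We will often use that a plurisubharmonic function on $B$ which is bounded above is constant.

\subsection{Compatible complex structures}\label{linear}
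Let $(T,\omega)$ be a real symplectic vector space. For $b\in\Bt$ let $J_b$ be a complex structure on $T$ such that $g_b=\omega(\cdot,J_b\cdot)$ is a Euclidean metric. Assume that $F_b=T_b^{0,1}\subset T_\CC$ depends holomorphically on $b$. All metrics are extended to Hermitian metrics on the complexification.

Along a disc, $F_t$ is the graph of a linear map $S(t):F_0\to\overline{F}_0$, which we extend by zero on $\overline{F}_0$. This is the bounded model of Siegel space. Thus $S$ is holomorphic, the adjoint of $S$ is its complex conjugate $\overline S$, and $\|S\|<1$. By the Schwarz lemma $\|S(t)\|\le|t|$. The real endomorphism $A=S+\overline S$ is self-adjoint for $g_0$, anticommutes with $J_0$, and lies in $\mathfrak{sp}(T)$. Since $F_t=(1+A)F_0$, we have
\begin{equation}\label{metric}
J_t=J_0\,\frac{1-A}{1+A},\qquad g_t(v,w)=g_0\Big(\frac{1-A}{1+A}\,v,w\Big),\qquad \frac{1-A}{1+A}=1-2A+2A^2+O(|t|^3).
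\end{equation}
The error term is bounded by a universal constant times $|t|^3$ for $|t|\le\frac12$, and
\begin{equation}\label{lipschitz}
\frac{1-|t|}{1+|t|}\,g_0\le g_t\le\frac{1+|t|}{1-|t|}\,g_0.
\end{equation}
The endomorphism $\theta=S'(0)$ depends linearly on $\xi=b'(0)$, and we write $\theta_\xi$ when needed. It has image in $T^{1,0}$ and vanishes on $T^{1,0}$. Put
$$\fa_b=\{\theta_\xi+\overline{\theta_\xi}\ :\ \xi\in T_b\Bt\}\subset\mathfrak{sp}(T).$$
Replacing $\xi$ by $i\xi$ shows that $J_b\fa_b=\fa_b$. By (\ref{metric}), along any smooth path in $\Bt$ we have
\begin{equation}\label{derivative}
\dot J=-2Ja,\qquad \dot g=-2g(a\,\cdot,\cdot),
\end{equation}
where $a\in\fa_b$ at each point $b$ of the path.

We call a vector \emph{fixed} if it is killed by all the $\fa_b$. Equivalently, $J_bv$ is independent of $b$. If $v$ is fixed then so is $J_bv$. We call a subspace \emph{stable} if it is preserved by all the $\fa_b$.

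\begin{lemma}\label{stable}
Let $W\subset T$ be stable.
\begin{enumerate}[(a)]
\item The subspace $J_bW$ and the $g_b$-orthogonal projection onto $W$ are independent of $b$. The projection commutes with all the $\fa_b$.
\item Let $U$ be the space of fixed vectors in $W$, and let $V=\sum_b\fa_bW$. Then $W=U\oplus V$. For every $b$ this sum is $g_b$-orthogonal and $J_bV=V$. The metric $g_b|_U$ is independent of $b$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $w\in W$ the derivative of $J_bw$ lies in $J_bW$ by (\ref{derivative}), so $J_bW$ is constant. Let $P$ be the orthogonal projection. We differentiate $g(w,(1-P)v)=0$ and use $aw\in W$ to get $g(w,\dot Pv)=0$. As $\dot Pv\in W$, this gives $\dot P=0$. The elements of $\fa_b$ are self-adjoint for $g_b$, so they commute with $P$. This proves (a).

The subspace $V$ is stable, and so by (a) is its orthogonal complement in $W$. The $\fa_b$ map this complement into $V$, hence kill it. Conversely, a fixed vector is $g_b$-orthogonal to $\fa_bW$ for each $b$, and the orthogonal complement of $U$ is independent of $b$. So $W=U\oplus V$ orthogonally. The constant subspace $J_bV$ contains $J_b\fa_bW=\fa_bW$ for all $b$, and therefore equals $V$. The last claim follows from (\ref{derivative}).
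\end{proof}

Endomorphisms of $T$ act on tensors as derivations.

\begin{lemma}\label{norm}
For each $m\ge1$ there is a constant $\kappa<1$ such that, for $\tau\in T_\CC^{\otimes m}$ and any disc, the function $N(t)=|\tau|_t^2$ satisfies at $t=0$
$$\ddb N=2\big(|\theta\tau|^2+|\bar\theta\tau|^2\big),\qquad |\partial N|^2\le\kappa\,N\,\ddb N.$$
Hence for $\tau\ne0$ the functions $\log N$, $N^{1/2}$ and $-(1+N)^{-\epsilon}$ are plurisubharmonic on $\Bt$, provided $\epsilon>0$ and $\kappa(1+\epsilon)\le1$. If one of them is pluriharmonic, then all the $\fa_b$ kill $\tau$, and $N$ is constant.
\end{lemma}
\begin{proof}
By (\ref{metric}), $g_t=g_0(e^{-2A}\cdot,\cdot)+O(|t|^3)$. So
$$N(t)=|\tau|^2-2\langle A\tau,\tau\rangle+2|A\tau|^2+O(|t|^3).$$
Since $A$ is harmonic in $t$, this gives the formula for $\ddb N$, and also $\partial N=-2\langle\theta\tau,\tau\rangle$.

Write $\tau=\sum_{j=0}^m\tau_j$, where $\tau_j$ has $j$ factors in $T^{1,0}$. Put $n_j=|\tau_j|^2$ and
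$$c_j=|\langle\theta\tau_j,\tau_{j+1}\rangle|=|\langle\tau_j,\bar\theta\tau_{j+1}\rangle|.$$
Omitting the terms with $n_jn_{j+1}=0$, we have $|\theta\tau|^2+|\bar\theta\tau|^2\ge\sum_jc_j^2(n_j^{-1}+n_{j+1}^{-1})$. The Cauchy--Schwarz inequality gives
$$|\partial N|^2\le4\Big(\sum_jc_j\Big)^2\le2\,\ddb N\,\sum_{j=0}^{m-1}\frac{n_jn_{j+1}}{n_j+n_{j+1}}.$$
On the simplex $\sum n_j=1$ the last sum is continuous. It is at most $\frac12-\frac14(n_0+n_m)$, with equality only if all the $n_j$ are equal. So its maximum is less than $\frac12$, which proves the inequality.

By the chain rule, $\ddb$ of each of the three functions is now at least a positive multiple of $\ddb N$. The remaining claims follow.
\end{proof}

\subsection{} We now let $T$ run through the tangent spaces of a symplectic manifold.

\begin{definition}\label{hitchintype}
A \emph{family of Hitchin type} over $B$ is a real-analytic symplectic manifold $(X,\omega)$, with an action of $\Gamma$ by analytic symplectomorphisms, and with complex structures $J_b$ for $b\in\Bt$ that make $\omega$ a K\"ahler form. We require that
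\begin{enumerate}[(a)]
\item $J$ is real-analytic on $\Bt\times X$, and $\gamma_*J_b=J_{\gamma b}$ for $\gamma\in\Gamma$;
\item for each $x\in X$, the subspace $T^{0,1}_{b,x}$ depends holomorphically on $b$;
\item\label{rigid} for each $\xi\in T_b\Bt$, the section $\rho(\xi)$ of $\Sym^2T^{1,0}_bX$ that corresponds to $\theta_\xi$ under $\omega$ is holomorphic on $(X,J_b)$.
\end{enumerate}
We call $\rho$ the \emph{symbol} of the family.
\end{definition}

These are the conditions on the complex structures in Hitchin's construction, and Andersen \cite{andersen} calls such families holomorphic and rigid. If $\nabla$ is the Levi-Civita connection of $g_b$, condition \ref{rigid} says that
\begin{equation}\label{holomorphic}
\nabla_f\,\theta_\xi=0\qquad\text{for all }f\in T_b^{0,1}X.
\end{equation}

\subsection{Local systems on curves}\label{curves}
Let $K$ be a compact connected Lie group, with an invariant inner product on its Lie algebra. For a connected projective manifold $Y$, we let $X(Y)\subset\Hom(\pi_1Y,K)/K$ be the set of classes whose stabiliser is the centre of $K$. For $K=\operatorname{U}(r)$ or $\SU(r)$ these are the irreducible local systems. We call a subset of $X(Y)$ semi-algebraic, or a real-analytic submanifold, if its preimage in a product of copies of $K$ is so.

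\begin{theorem}[{\cite{NS,ramanathan,goldman84,hitchin,ADW}}]\label{hitchin}
Let $\mathcal C\to B$ be a smooth projective family of connected curves of genus at least two, with fibre $C$. Then $X(C)$, with Goldman's form and the complex structures of the moduli spaces of stable bundles, is a family of Hitchin type. Up to a non-zero constant, $\rho(\xi)$ is the quadratic form
$$\Phi\longmapsto\big\langle\kappa_{\mathcal C/B}(\xi),(\Phi,\Phi)\big\rangle$$
on the cotangent space $H^0(C_b,\ad E\otimes K_{C_b})$, where $\kappa_{\mathcal C/B}$ is the Kodaira--Spencer map.
\end{theorem}

Indeed, the tangent space at a representation $\alpha$ is $H^1(C,\ad\alpha)$, the form $\omega$ is the cup product, and $F_b$ is the Hodge filtration. The formula for $\rho$ is Griffiths' formula for the derivative of $F_b$. Analyticity holds because the harmonic forms are the kernels, of constant dimension, of an analytic family of elliptic operators.

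\begin{lemma}\label{finitevolume}
Every semi-algebraic submanifold $Z\subset X(C)$ has finite volume for $g_b$.
\end{lemma}
\begin{proof}
Choose a compactly supported function $\chi$ on the universal cover of $C_b$ whose translates form a partition of unity. The class of a group cocycle $c$ is represented by the form $d\sum_\gamma\chi(\gamma^{-1}\,\cdot)\,c(\gamma)$. As $\ad\alpha$ is orthogonal, the $L^2$ norm of this form is at most a constant times the largest value of $|c|$ on a fixed finite set of generators, uniformly in $\alpha$. The harmonic representative has smaller norm. So the projection from representations to $X(C)$ has bounded differential.

The preimage of $Z$ has a semi-algebraic subset that meets each conjugacy class once. This subset is bounded and has dimension $\dim Z$, so it has finite Hausdorff measure in that dimension. The claim follows.
\end{proof}

\section{Geometry of invariant submanifolds}\label{geometry}

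In this section and the next, $X$ is a family of Hitchin type, and $Z\subset X$ is a connected, $\Gamma$-invariant, real-analytic submanifold of finite volume and positive dimension. By (\ref{lipschitz}), finiteness of the volume does not depend on $b$. We do not assume that $Z$ is closed or complex.

\subsection{The invariant measure}

\begin{proposition}\label{volume}
The tangent spaces of $Z$ are stable. The Riemannian measure $\mu$ of $(Z,g_b)$ is independent of $b$, and hence $\Gamma$-invariant.
\end{proposition}
\begin{proof}
In local coordinates on $Z$ the volume density is $|\tau|_b$, where $\tau$ is the wedge product of the coordinate vector fields. By Lemma \ref{norm} its logarithm is plurisubharmonic in $b$. This property is preserved by integration, so $\varphi(b)=\log\Vol(Z,g_b)$ is a plurisubharmonic function on $B$.

Pull $\varphi$ back to a smooth algebraic curve mapping to $B$, and consider a punctured disc at infinity with coordinate $z$. By (\ref{lipschitz}), $\varphi$ is Lipschitz for the Poincar\'e metric of this punctured disc. So $\varphi=O(\log\log|z|^{-1})$. The maximum principle for $\varphi+\epsilon\log|z|$, with $\epsilon\to0$, shows that $\varphi$ is bounded above near the puncture. Hence $\varphi$ is constant on every curve, and therefore on $B$.

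Now integrate the sub-mean value inequality for $|\tau|_b$ over $Z$. Since the total volume is constant, the inequality is an equality at every point of $Z$. By Lemma \ref{norm}, $|\tau|_b$ is constant and the $\fa_b$ kill $\tau$. As $\tau$ is decomposable, they preserve the subspace that it represents.
\end{proof}

\subsection{The fixed and the variable part}
Lemma \ref{stable} gives a decomposition $T_xZ=U_x\oplus V_x$ at each point. Let $Z'\subset Z$ be the set where $\dim V_x$ is maximal. Its complement is defined by the vanishing of analytic minors. So $Z'$ is open, dense, $\Gamma$-invariant and of full measure. On $Z'$ we get $\Gamma$-invariant analytic subbundles $U$ and $V$, which we call the \emph{fixed} and the \emph{variable} part. We write $p_U$ and $p_V$ for the projections, and $h=g_b(p_U\cdot,p_U\cdot)$. These tensors are independent of $b$ and $\Gamma$-invariant.

\begin{lemma}\label{invtensor}
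Every continuous $\Gamma$-invariant tensor field $\tau$ on $Z'$ is killed by all the $\fa_b$.
\end{lemma}
\begin{proof}
Using the projection $TX|_Z\to TZ$ of Lemma \ref{stable}, and the identification of $T^*X$ with $TX$ by $\omega$, we regard $\tau$ as an invariant section of $TX^{\otimes m}$ over $Z'$. The function
$$b\longmapsto-\int_{Z'}(1+|\tau|_b^2)^{-\epsilon}\,d\mu$$
descends to $B$, and it is bounded and plurisubharmonic by Lemma \ref{norm}. So it is constant. As in the previous proof, the integrand is then pluriharmonic at every point, and Lemma \ref{norm} applies.
\end{proof}

\begin{theorem}\label{foliations}
Both $U$ and $V$ are integrable. Near each point of $Z'$ there are coordinates $(y,z)$ such that $U$ is spanned by the $\partial/\partial y_i$, $V$ is spanned by the $\partial/\partial z_j$, and $h$ depends only on $y$.
\end{theorem}
\begin{proof}
We apply Lemma \ref{invtensor} to three tensors, and use each time that the $\fa_b$ kill $U$.

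The first is $(u,u')\mapsto p_V[u,u']$, for $u,u'\in U$. By the lemma its values are fixed vectors. They lie in $V$, so they vanish and $U$ is integrable.

The second is the Lie derivative $(v,u,u')\mapsto(\mathcal L_vh)(u,u')$, for $v\in V$ and $u,u'\in U$. It is a tensor because $h(v,\cdot)=0$. By the lemma it vanishes when $v\in\fa_bV$. These spaces span $V$, so the tensor is zero.

The third is $\beta(v,v')=p_U[v,v']$, for $v,v'\in V$. It remains to show that $\beta=0$, and this is where holomorphicity of the symbol is used. Fix $x\in Z'$ and $u\in U_x$, and let $u''\in T_xX\otimes\CC$ be the $(0,1)$-part of $u$. It is independent of $b$ and is killed by every $\theta$ and $\bar\theta$. In particular $\omega(V_x,u'')=0$. So
$$\beta_u(v,v')=\omega(\beta(v,v'),u'')=\omega([v,v'],u'')$$
is a complex two-form on $V_{x,\CC}$ that does not depend on $b$. Lemma \ref{invtensor} gives
\begin{equation}\label{betainv}
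\beta_u(\theta v,v')=-\beta_u(v,\theta v'),\qquad\beta_u(\bar\theta v,v')=-\beta_u(v,\bar\theta v').
\end{equation}
Fix $b$ and $\theta=\theta_\xi$. Let $w$ be a local section of $V_\CC$ and $f$ a local section of $V^{0,1}_b$. By (\ref{holomorphic}),
$$[f,\theta w]=\theta(\nabla_fw)-\nabla_{\theta w}f.$$
The first term is $\omega$-orthogonal to $u''$ because $\theta u''=0$. So is the second, because it has type $(0,1)$. Thus $\beta_u(\theta w,f)=0$. The same holds for $f$ of type $(1,0)$, by (\ref{betainv}) and $\theta f=0$. Hence $\theta V_{x,\CC}\subset\ker\beta_u$.

By (\ref{betainv}) the kernel of $\beta_u$ is preserved by $\bar\theta$. Since $\bar\theta$ is the adjoint of $\theta$, we get $\bar\theta V_{x,\CC}=\bar\theta\theta V_{x,\CC}\subset\ker\beta_u$. As $b$ and $\xi$ vary, these images span $V_{x,\CC}$, so $\beta_u=0$. On real vectors the imaginary part of $\beta_u$ is $\frac12h(\beta,u)$. Since $u$ was arbitrary, $\beta=0$.
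\end{proof}

\subsection{Complex submanifolds}
By Lemma \ref{stable}, $Z$ is complex for one $J_b$ if and only if it is complex for all of them.

\begin{theorem}\label{splitting}
Suppose that $Z$ is complex. Then $TZ=U\oplus V$ extends to all of $Z$, and is parallel for every $g_b$. Each point of $Z$ has a neighbourhood on which, for all $b$ at once,
$$(Z,\omega,J_b)\cong(Z_1,\omega_1,J_1)\times(Z_2,\omega_2,J_{2,b}),$$
with $U=TZ_1$ and $V=TZ_2$.
\end{theorem}
\begin{proof}
We first work in the coordinates of Theorem \ref{foliations}. Now $U$ is complex as well, so $\omega=\omega_1+\omega_2$ with $\omega_1\in\Lambda^2U^*$ and $\omega_2\in\Lambda^2V^*$. Since $d\omega=0$, the form $\omega_1$ depends only on $y$ and $\omega_2$ depends only on $z$. The complex structure on $U$ is determined by $h$ and $\omega_1$, so it depends only on $y$. We must show that the complex structure on $V$ is independent of $y$.

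Fix $z$. The fibres of $V$ are then identified with a single symplectic vector space, in which we have the subspaces $F_{b,y}=V^{0,1}_{b,y}$. These depend holomorphically on $b$. They also depend holomorphically on $y$: if $f$ is a section of $V^{0,1}_b$ and $\bar u$ is a $(0,1)$-field in the variables $y$, then the derivative $[\bar u,f]$ has type $(0,1)$ because $J_b$ is integrable.

So for $u\in U_x^{1,0}$ we can differentiate $F_{b,y}$ in the direction $u$. As in \S\ref{linear}, this gives an endomorphism $n_u(b)$ of $V_{x,\CC}$ with image in $V^{1,0}_{b,x}$. Let $Q(b,x)$ be the sum of the squared Hilbert--Schmidt norms $|n_u(b)|_b^2$ over an orthonormal basis of $U^{1,0}_x$. This is a smooth $\Gamma$-invariant function on $\Bt\times Z'$. The Schwarz lemma on small holomorphic discs in the variables $y$, which can be chosen independently of $b$, shows that
$$Q^*(x)=\sup_{b\in\Bt}Q(b,x)<\infty.$$
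The function $Q^*$ is measurable and $\Gamma$-invariant.

Take a disc $b(t)$ and write $x=(y_0,z)$. Write $F_{b(t),y}$ as the graph of $S(t,y)$ over $F_{b(0),y_0}$. Let $s(t)$ be the derivative of $S(t,\cdot)$ at $y_0$ in the direction $u$; it is holomorphic in $t$. With $A=A(t,y_0)$ we have
$$n_u(b(t))=(1-A)^{-1}s\,(1+A)^{-1}=s+\overline Ss-s\overline S+O(|t|^2).$$
By (\ref{metric}), $(1+A)(1-A^2)^{-1/2}$ is an isometry from $g_0$ to $g_t$. Therefore
$$|n_u(b(t))|_t^2=\big|(1-A^2)^{-1/2}s\,(1-A^2)^{-1/2}\big|_0^2=|s|^2+|\overline Ss|^2+|s\overline S|^2+O(|t|^4).$$
At $t=0$ this gives
\begin{equation}\label{curvature}
\ddb\,|n_u|^2=|s'|^2+|\bar\theta s|^2+|s\bar\theta|^2.
\end{equation}
So $\int_{Z'}Q(b,x)(1+Q^*(x))^{-1}d\mu(x)$ is a bounded plurisubharmonic function on $B$, and is constant. Hence (\ref{curvature}) vanishes for all $x$ and all discs. The expansion of $n_u$ now shows that $n_u(b)$ is independent of $b$. Its image lies in $V^{1,0}_{b,x}$ for every $b$, so it consists of fixed vectors and is zero. This proves the product decomposition on $Z'$.

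To extend it, let $O\subset Z$ be a ball and fix $b$. For a real-analytic metric on a simply connected manifold, a parallel tensor on a connected open subset extends to a global parallel tensor \cite[Chapter II, \S 10]{KN}. So the restriction of $p_U$ to one component of $O\cap Z'$ extends to a parallel orthogonal projection $p$ on $O$. By analyticity, all the $\fa_{b'}$ kill the image of $p$. Comparing ranks, we find $p=p_U$ on all of $O\cap Z'$. Thus $p_U$ extends analytically to $Z$. By continuity the extension is $\Gamma$-invariant, and is complex linear and parallel for every $b$. The local de Rham decomposition finishes the proof.
\end{proof}

When $Z$ is complex, $U$ and $V$ will from now on denote the extended bundles.

\section{The ergodic decomposition}\label{ergodic}

\subsection{The resolvent as a function on the base}
Let $O$ be a $\Gamma$-invariant open subset of $Z'$, or of $Z$ if $Z$ is complex. Let $W$ be a finite-dimensional orthogonal representation of $\Gamma$. We write $H=H^1_0(O,W)$ for the completion of the smooth compactly supported functions in the first Sobolev norm. By (\ref{lipschitz}) this space does not depend on $b$. Let $\Delta_b\ge0$ be the corresponding self-adjoint Laplacian, that is, the Friedrichs extension. No completeness of the metric is needed.

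For a function $u$, define the section $X_u$ of $V\otimes W$ by $\omega(X_u,\cdot)=du$ on $V$. In the coordinates of Section \ref{geometry}, $\mu$ is the product of a measure in $y$ and the Liouville measure of the leaves of $V$. So the fields $X_u$ preserve $\mu$, and
\begin{equation}\label{isotropy}
\int_O\omega(X_u,X_v)\,d\mu=0\qquad\text{for all }u,v\in H,
\end{equation}
where we contract with the inner product of $W$.

\begin{proposition}\label{resolvent}
Let $f\in L^2(O,W)$ be $\Gamma$-invariant and let $\lambda>0$. Then $u_b=(\lambda+\Delta_b)^{-1}f$ is independent of $b$ and $\Gamma$-invariant, and its derivatives along $V$ vanish.
\end{proposition}
\begin{proof}
The quadratic form of $\lambda+\Delta_b$ is
$$E_b(u)=e(u)+\int_Og_b(X_u,X_u)\,d\mu,\qquad e(u)=\lambda\|u\|^2+\big\|du|_U\big\|^2,$$
and $e$ does not depend on $b$. Consider
$$\Psi(b)=\langle f,u_b\rangle=\max_{u\in H}\big(2\langle f,u\rangle-E_b(u)\big).$$
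This is a continuous function on $B$ with $0\le\Psi\le\|f\|^2/\lambda$.

We compute its Laplacian along a disc. By (\ref{metric}) and the bound $\|S(t)\|\le|t|$, the $E_t$ form a real-analytic family of bounded coercive forms on $H$. Hence in $H$ we have
$$u_t=u+w+O(|t|^2),\qquad w=tv+\bar t\bar v,$$
with $u=u_0$ and $v\in H\otimes\CC$. Evaluating the functional at $u+w$ in place of its maximiser $u_t$ changes it by $O(|t|^4)$. Using (\ref{metric}) and $E_0(u,w)=\langle f,w\rangle$, we obtain
$$\Psi(t)=\Psi(0)+2\langle AX_u,X_u\rangle-E_0(w)+4\langle AX_u,X_w\rangle-2\|AX_u\|^2+O(|t|^3).$$
All inner products here are those of $L^2$ at $t=0$. The second term is harmonic in $t$. Collecting the coefficient of $|t|^2$ gives
$$\ddb\Psi(0)=-2e(v)-2\|X_v\|^2+8\operatorname{Re}\langle\theta X_u,X_v\rangle-4\|\theta X_u\|^2.$$
Now $-i\,\omega(X_v,X_{\bar v})=|X_v^{1,0}|^2-|X_v^{0,1}|^2$. So (\ref{isotropy}) implies $\|X_v\|^2=2\|X_v^{1,0}\|^2$. Since $\theta X_u$ has type $(1,0)$, the last three terms form a square:
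\begin{equation}\label{key}
\ddb\Psi(0)=-2e(v)-4\,\big\|X_v^{1,0}-\theta X_u\big\|^2.
\end{equation}
Thus $-\Psi$ is a bounded plurisubharmonic function on $B$, and is constant. By (\ref{key}), for every disc we get first $v=0$ and then $\theta X_u=0$.

The first equation says that $u_b$ is independent of $b$. As $\gamma u_b=u_{\gamma b}$, it is $\Gamma$-invariant. We apply the second equation to a countable dense set of pairs $(b,\xi)$. It shows that the components of $X_u$ are fixed vectors at almost every point. Over $Z'$ the bundle $V$ contains no non-zero fixed vector, so $X_u=0$ almost everywhere.
\end{proof}

\subsection{Invariant functions}
Let $L^2_V\subset L^2(Z)$ be the closed subspace of functions whose derivatives along $V$ vanish in the sense of distributions. This condition is imposed on $Z'$ in general, and on all of $Z$ if $Z$ is complex.

\begin{theorem}\label{fixedpart}
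Every finite-dimensional $\Gamma$-invariant subspace of $L^2(Z)$ is contained in $L^2_V$. If $Z$ is compact and complex, these subspaces span a dense subspace of $L^2_V$.
\end{theorem}
\begin{proof}
Taking real and imaginary parts, it suffices to consider a subspace $W$ of real functions. If $w_i$ is an orthonormal basis of $W$, then $f=\sum_iw_i\otimes w_i$ is an invariant element of $L^2(Z,W)$. It is the limit in $L^2$ of $\lambda(\lambda+\Delta_b)^{-1}f$ as $\lambda\to\infty$. So the first claim follows from Proposition \ref{resolvent}.

Suppose $Z$ is compact and complex. By Theorem \ref{splitting}, $\Delta_b=\Delta_U+\Delta_{V,b}$, where the two summands commute and $\Delta_U$ is independent of $b$. The space $L^2_V$ is the kernel of $\Delta_{V,b}$, so it is the closed sum of its intersections with the eigenspaces of $\Delta_b$. These intersections are finite-dimensional. They are the eigenspaces of $\Delta_U$ in $L^2_V$, and $\Delta_U$ commutes with $\Gamma$.
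\end{proof}

Recall that an action is \emph{weakly mixing} if every finite-dimensional invariant subspace of $L^2$ consists of constants. This implies ergodicity.

\begin{corollary}\label{product}
If $Z$ is compact, complex and simply connected, then there is a $\Gamma$-equivariant K\"ahler product decomposition
$$(Z,J_b)=Z^{\mathrm{fix}}\times Z_b^{\mathrm{var}}.$$
The first factor does not depend on $b$, and $\Gamma$ acts on it by holomorphic isometries. The action on the second factor is weakly mixing.
\end{corollary}
\begin{proof}
Apply de Rham's theorem to the splitting of Theorem \ref{splitting}. Then apply Theorem \ref{fixedpart} to functions pulled back from the second factor.
\end{proof}

\subsection{Orbit closures}

\begin{theorem}\label{closures}
Up to null sets, the $\sigma$-algebra of $\Gamma$-invariant subsets of $Z$ is generated by countably many invariant real-analytic functions on $Z'$.

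Moreover, there is an invariant open subset $Z_0\subset Z'$ of full measure with the following property. For almost every $x$, the closure of $\Gamma x$ in $Z_0$ is a real-analytic submanifold. It is a union of leaves of $V|_{Z_0}$, and it carries an ergodic invariant probability measure with positive analytic density.
\end{theorem}
\begin{proof}
Take $O=Z'$. By Proposition \ref{resolvent}, the closed subspace $L^2(Z)^\Gamma$ is preserved by $(1+\Delta_b)^{-1}$, and hence by the spectral projections of $\Delta_b$. So it has a countable dense subset consisting of functions $f_i$ with $\|\Delta_b^jf_i\|\le R_i^j\|f_i\|$ for all $j$. Such functions are real-analytic by the theorem of Kotake and Narasimhan \cite{kotake}. This proves the first claim.

Let $Z_0$ be the set where the rank of the family $(df_i)$ is locally constant. It is open and invariant, and has full measure by analyticity. We cover it by countably many boxes $O_1\times O_2$ in which some of the $f_i$ are coordinates on $O_1$ and all the $f_i$ depend only on $O_1$. A fibre of $(f_i):Z_0\to\RR^{\mathbb N}$ meets such a box in a single slice or not at all. So the fibres are closed analytic submanifolds. By Theorem \ref{fixedpart} they are unions of leaves of $V|_{Z_0}$.

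By the first claim, the disintegration of $\mu$ along these fibres is its ergodic decomposition. By Fubini's theorem and uniqueness of disintegration, almost every conditional measure restricts, in each box, to a non-negative constant times a positive analytic density on the slice. Its support is therefore a union of connected components of the fibre, on which it has positive analytic density. Finally, almost every orbit of an ergodic measure is dense in the support.
\end{proof}

Without a fixed part we can say much more about the exceptional set. Note that if $U=0$ then $TZ=V$ on a dense subset, so $Z$ is complex.

\begin{theorem}\label{dense}
Suppose that $U=0$. Then $\Gamma$ is weakly mixing on $Z$, and the set of points whose orbit is not dense in $Z$ has Hausdorff dimension at most $\dim_\RR Z-2$.
\end{theorem}
\begin{proof}
Since $Z$ is connected, $L^2_V$ consists of the constants, and Theorem \ref{fixedpart} gives weak mixing.

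Let $O\subset Z$ be a non-empty invariant open set. By ergodicity it has full measure. Apply Proposition \ref{resolvent} on $O$ with $f=1$. The resulting non-zero element of $H^1_0(O)$ is invariant, and so is constant by ergodicity. Thus $1\in H^1_0(O)$.

Choose smooth functions $\varphi_n$ with compact support in $O$ that converge to $1$ in the Sobolev norm. The functions $1-\varphi_n$ equal $1$ near $Z\setminus O$. As $O$ has full measure, they tend to $0$ in $H^1(Z)$. So compact subsets of $Z\setminus O$ have zero $2$-capacity, and hence Hausdorff dimension at most $\dim_\RR Z-2$ \cite[Chapter 2]{HKM}.

If $O_i$ is a countable basis of non-empty open sets, the points with non-dense orbit form the set $\bigcup_i(Z\setminus\Gamma O_i)$. This proves the bound.
\end{proof}

\begin{remark}
The bound is sharp. For the square of a non-isotrivial family of elliptic curves, $U=0$ and the diagonal is an invariant subset of real codimension two.
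\end{remark}

\section{The fixed part of a smooth projective family}\label{projective}

\subsection{} Let $\mathcal Y\to B$ be a smooth projective morphism with connected fibres of dimension $n\ge1$, and fix a relatively ample class $\eta$. If $n=1$ we assume that the genus is at least two. Let $Y$ be a fibre, and let $K$ and $X(Y)$ be as in \S\ref{curves}. The group $\Gamma$ acts on $X(Y)$. For each $b\in\Bt$, the Zariski tangent space $H^1(Y_b,\ad\alpha)$ carries a Hodge structure of weight one, polarised by $\eta$. This gives a complex structure $J_b$ and a metric $g_b$ on it.

\begin{theorem}\label{main}
Let $Z\subset X(Y)$ be a connected, $\Gamma$-invariant, semi-algebraic, real-analytic submanifold of positive dimension.
\begin{enumerate}[(a)]
\item The Riemannian measure of $(Z,g_b)$ is finite, independent of $b$, and $\Gamma$-invariant.
\item On a dense invariant open set of full measure, $TZ=U\oplus V$, where $U$ consists of the vectors $v$ with $J_bv$ independent of $b$. The summands are integrable, $\Gamma$-invariant and independent of $b$. For every $b$ they are $g_b$-orthogonal and $J_bV=V$. The metric on $U$ is independent of $b$, and is invariant under $\Gamma$ and along the leaves of $V$.
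\item If $Z$ is complex, the splitting extends to all of $Z$ and is a local K\"ahler product for every $b$. This is the case whenever $Z$ is open in $X(Y)$.
\item Every function in $L^2(Z)$ whose translates span a finite-dimensional space is constant along the leaves of $V$.
\item In an invariant open set of full measure, the closure of almost every orbit is a real-analytic submanifold with an ergodic invariant analytic volume.
\item If $U=0$, the action is weakly mixing, and all orbits are dense in $Z$ outside a set of Hausdorff dimension at most $\dim_\RR Z-2$.
\end{enumerate}
\end{theorem}
\begin{proof}
We reduce to curves. If $n>1$, let $B'\to B$ parametrise the $(n-1)$-tuples of hypersurfaces of a fixed large degree that cut out a smooth curve $C$ in a fibre. It is a dense open subset of a product of projective bundles over $B$, so $\pi_1(B')\to\Gamma$ is surjective. By the Lefschetz theorem $\pi_1C\to\pi_1Y$ is surjective. So restriction embeds $Z$ in $X(C)$ as an invariant semi-algebraic submanifold.

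The inclusion $H^1(Y_b,\ad\alpha)\subset H^1(C,\ad\alpha)$ respects the Hodge structures. Since the class of $C$ is a multiple of $\eta^{n-1}$, it respects the metrics up to a constant. By Theorem \ref{hitchin} and Lemma \ref{finitevolume}, the results of Sections \ref{geometry} and \ref{ergodic} apply to $Z$ over $B'$. The statements now follow, in order, from Proposition \ref{volume} and Theorems \ref{foliations}, \ref{splitting}, \ref{fixedpart}, \ref{closures} and \ref{dense}.

It remains to check that $Z$ is complex when it is open in $X(Y)$. By Goldman and Millson \cite{GM}, the germ of $X(Y)$ at $\alpha$ is that of the cone $\{u\in H^1(Y,\ad\alpha):[u,u]=0\}$. At a point of $Z$ this cone is therefore $T_\alpha Z$. The three Hodge components of $[u,u]$ vanish separately, so the cone is preserved by $J_b$.
\end{proof}

\begin{remark}
Any invariant semi-algebraic subset of $X(Y)$ is a real-analytic manifold on a dense invariant subset with finitely many components. After a finite \'etale base change each component is invariant, and the theorem applies to it. This covers $X(Y)$ itself, which may be singular or non-reduced, and the real Zariski closure in $X(Y)$ of any orbit.
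\end{remark}

\begin{remark}
For $K=\operatorname{U}(1)$ and $Z=\Pic^0(Y)$, the bundle $U$ is the flat unitary summand in Fujita's decomposition. This summand can have infinite monodromy \cite{CD}, and then its leaves are not closed. So the local product in (c) cannot in general be made global on a finite cover.
\end{remark}

\section{Higher-rank Prym varieties}\label{pryms}

\subsection{A criterion for the fixed part to vanish}
Theorem \ref{splitting} turns the vanishing of $U$ into a question about one member of the family. We return to the setting of Section \ref{geometry}.

\begin{proposition}\label{criterion}
Suppose that $Z$ is complex, and that for some $b$ a connected finite \'etale cover $M$ of $(Z,J_b)$ has the following properties:
\begin{enumerate}[(a)]
\item $M$ is Zariski open in a normal projective variety $\overline M$, with complement of codimension at least two;
\item $\Pic(M)\otimes\QQ$ is generated by a line bundle with a Hermitian metric whose curvature is a non-zero multiple of $\omega$;
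\item the canonical bundle of $M$ is not torsion.
\end{enumerate}
Then $U=0$ or $V=0$.
\end{proposition}
\begin{proof}
Suppose both are non-zero. The projections $p_U$ and $p_V$ are parallel, so they are holomorphic endomorphisms of $TM$. By (a) they extend to the reflexive tangent sheaf of $\overline M$, so they are algebraic. If $L$ is the generator in (b), we can therefore write $\det U=a_UL$ and $\det V=a_VL$ with $a_U,a_V\in\QQ$.

By (a) there is a smooth complete intersection curve $D\subset M$ whose tangent line at some point lies in neither $U$ nor $V$. For a $(1,1)$-form $\psi$ on $M$, apply $p_V$ to its holomorphic argument, and let $I(\psi)$ be the integral of the result over $D$. Since $p_V$ is holomorphic, $I$ vanishes on $\bar\partial$-exact forms. By the choice of $D$ we have $I(\omega)=\int_D\omega_2>0$.

The curvature of $\det U$ is locally pulled back from the first factor in Theorem \ref{splitting}, so $I$ vanishes on it. Up to a non-zero constant, this curvature has the same Dolbeault class as $a_U\omega$. Hence $a_U=0$. In the same way $a_V=0$, which contradicts (c).
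\end{proof}

\subsection{} Let $\widetilde{\mathcal C}\to\mathcal C\to B$ be a family of connected \'etale double covers of smooth projective curves of genus $g$, with involution $\sigma$. Assume that $r\ge3$ and $g\ge2$, or that $r=2$ and $g\ge3$. The involution $E\mapsto\sigma^*E^*$ acts on the moduli space of stable bundles of rank $r$ and trivial determinant on a fibre $\widetilde C$. Let $Z^+$ and $Z^-$ be the loci of $\sigma$-symmetric and $\sigma$-alternating bundles in its fixed set. The second is considered only for even $r$. We need the following facts.

\begin{theorem}[{\cite{zelaci}, \cite[\S\S 3.1, 3.2, 4.1, 4.3]{BBMP}}]\label{zelaci}
The varieties $Z^\pm$ are smooth and connected. Moreover:
\begin{enumerate}[(a)]
\item there is an \'etale cover $\mathcal N^{\pm,s}\to Z^\pm$ of degree at most two, which is open in the normal projective higher-rank Prym variety, with complement of codimension at least two;
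\item $\Pic(\mathcal N^{\pm,s})$ is infinite cyclic and generated by the Pfaffian bundle $\mathcal P$, the determinant bundle pulls back to $\mathcal P^2$, and the canonical bundle is $\mathcal P^{-2r}$;
\item the Prym--Hitchin map $T^*Z^\pm\to\bigoplus_{i=2}^rH^0(C,(K_C\otimes\Delta)^i)$ is dominant, where $\Delta$ is the two-torsion line bundle of the cover.
\end{enumerate}
\end{theorem}

For (c), note that the fibres are isotropic and that the target has the same dimension as $Z^\pm$.

\begin{theorem}\label{prym}
If $\mathcal C\to B$ is not isotrivial, then $Z^\pm$ has no fixed part. The monodromy is weakly mixing on $Z^\pm$, and its orbits are dense outside a set of Hausdorff dimension at most $2(g-1)(r^2-1)-2$.
\end{theorem}
\begin{proof}
Take $K=\SU(r)$. By the theorem of Narasimhan and Seshadri, the involution acts on $X(\widetilde C)$ by pull-back along $\sigma$ followed by complex conjugation. It is algebraic, it commutes with $\Gamma$, and it is holomorphic for each $J_b$. The sign $\pm$ is constant in families. So $Z^\pm$ is a connected, invariant, semi-algebraic complex submanifold of $X(\widetilde C)$.

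The Quillen metric on the determinant bundle has curvature a non-zero multiple of $\omega$ \cite{quillen}. So by Theorem \ref{zelaci}, Proposition \ref{criterion} applies with $M=\mathcal N^{\pm,s}$, and $U=0$ or $V=0$.

By Theorem \ref{hitchin}, the restriction of $\theta_\xi$ to $TZ^\pm$ corresponds, up to a non-zero constant, to the quadratic form
$$\Phi\longmapsto\big\langle\kappa_{\mathcal C/B}(\xi),\tr\Phi^2\big\rangle$$
on anti-invariant Higgs fields, where $\tr\Phi^2\in H^0(C_b,K_{C_b}^2)$. This is the Prym--Hitchin symbol of \cite[\S 5]{BBMP}. Since the family is not isotrivial, $\kappa_{\mathcal C/B}(\xi)\ne0$ for some $\xi$. By Theorem \ref{zelaci}(c) the symbol is then non-zero. Hence $V\ne0$, so $U=0$, and Theorem \ref{dense} applies. The complex dimension of $Z^\pm$ is $(g-1)(r^2-1)$.
\end{proof}

\begin{remark}
By \cite{DN}, Proposition \ref{criterion} also applies to the moduli space of stable bundles of rank $r$ and trivial determinant when $(r,g)\ne(2,2)$. In that range the ergodicity theorems of \cite{goldman97,PX,banerjee} for $\SU(r)$ and closed surfaces thus become instances of the absence of a fixed part.
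\end{remark}

\begin{thebibliography}{99}

\bibitem{andersen} J.~E. Andersen, \emph{Hitchin's connection, Toeplitz operators, and symmetry invariant deformation quantization}, Quantum Topol. \textbf{3} (2012), 293--325.

\bibitem{ADW} S. Axelrod, S. Della Pietra and E. Witten, \emph{Geometric quantization of Chern--Simons gauge theory}, J. Differential Geom. \textbf{33} (1991), 787--902.

\bibitem{BBMP} T. Baier, M. Bolognesi, J. Martens and C. Pauly, \emph{The Prym--Hitchin connection and anti-invariant level-rank duality}, arXiv preprint, 2024.

\bibitem{BBMP25} T. Baier, M. Bolognesi, J. Martens and C. Pauly, \emph{Abelianization of the $\mathrm{SL}_2$ Hitchin connection at level four}, arXiv:2512.13307.

\bibitem{banerjee} I. Banerjee, \emph{Monodromy action on character varieties for Lefschetz pencils}, arXiv:2608.01700.

\bibitem{CDM} S. Cantat, C. Dupont and F. Martin-Baillon, \emph{Dynamics on Markov surfaces: classification of stationary measures}, arXiv preprint, 2024.

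\bibitem{CD} F. Catanese and M. Dettweiler, \emph{Answer to a question by Fujita on variation of Hodge structures}, Adv. Stud. Pure Math. \textbf{74} (2017), 73--102.

\bibitem{deligne} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

\bibitem{DN} J.-M. Drezet and M.~S. Narasimhan, \emph{Groupe de Picard des vari\'et\'es de modules de fibr\'es semi-stables sur les courbes alg\'ebriques}, Invent. Math. \textbf{97} (1989), 53--94.

\bibitem{EK} H. Esnault and M. Kerz, \emph{A non-abelian version of Deligne's fixed part theorem}, arXiv preprint, 2024.

\bibitem{filip} S. Filip, \emph{Semisimplicity and rigidity of the Kontsevich--Zorich cocycle}, Invent. Math. \textbf{205} (2016), 617--670.

\bibitem{forni} G. Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. \textbf{155} (2002), 1--103.

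\bibitem{FGLM} G. Forni, W. Goldman, S. Lawton and C. Matheus, \emph{Non-ergodicity on $\mathrm{SU}(2)$ and $\mathrm{SU}(3)$ character varieties of the once-punctured torus}, Ann. H. Lebesgue \textbf{7} (2024).

\bibitem{goldman84} W. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. \textbf{54} (1984), 200--225.

\bibitem{goldman97} W. Goldman, \emph{Ergodic theory on moduli spaces}, Ann. of Math. \textbf{146} (1997), 475--507.

\bibitem{GM} W. Goldman and J. Millson, \emph{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES \textbf{67} (1988), 43--96.

\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, \emph{Nonlinear potential theory of degenerate elliptic equations}, Oxford University Press, 1993.

\bibitem{hitchin} N. Hitchin, \emph{Flat connections and geometric quantization}, Comm. Math. Phys. \textbf{131} (1990), 347--380.

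\bibitem{KP} L. Katzarkov and T. Pantev, \emph{Nonabelian $(p,p)$ classes}, in Motives, polylogarithms and Hodge theory, Part II, International Press, 2002.

\bibitem{KPS} L. Katzarkov, T. Pantev and C. Simpson, \emph{Density of monodromy actions on non-abelian cohomology}, Adv. Math. \textbf{179} (2003), 155--204.

\bibitem{KN} S. Kobayashi and K. Nomizu, \emph{Foundations of differential geometry I}, Interscience, 1963.

\bibitem{kotake} T. Kotake and M.~S. Narasimhan, \emph{Regularity theorems for fractional powers of a linear elliptic operator}, Bull. Soc. Math. France \textbf{90} (1962), 449--471.

\bibitem{NS} M.~S. Narasimhan and C.~S. Seshadri, \emph{Stable and unitary vector bundles on a compact Riemann surface}, Ann. of Math. \textbf{82} (1965), 540--567.

\bibitem{PX} D. Pickrell and E. Xia, \emph{Ergodicity of mapping class group actions on representation varieties, I. Closed surfaces}, Comment. Math. Helv. \textbf{77} (2002), 339--362.

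\bibitem{quillen} D. Quillen, \emph{Determinants of Cauchy--Riemann operators over a Riemann surface}, Funct. Anal. Appl. \textbf{19} (1985), 31--34.

\bibitem{ramanathan} A. Ramanathan, \emph{Stable principal bundles on a compact Riemann surface}, Math. Ann. \textbf{213} (1975), 129--152.

\bibitem{schmid} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. \textbf{22} (1973), 211--319.

\bibitem{zelaci} H. Zelaci, \emph{Hitchin systems for invariant and anti-invariant vector bundles}, Trans. Amer. Math. Soc. \textbf{375} (2022).

\end{thebibliography}

\end{document}
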